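\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\I}{\mathbf I}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\slice}{sl}

\begin{document}

\title{Convergence of the area in codimension two\\ under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
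\maketitle

\begin{abstract}
\noindent
Let closed oriented $n$-manifolds with Ricci curvature bounded below converge to a space $X$ without collapsing. We prove that the area of integral $(n-2)$-cycles $\Gamma$-converges to the Ambrosio--Kirchheim mass of $X$, in the class dual to any element of $\check H^2(X;\Z)$. Hence least areas converge, and minimizers subconverge to minimizers. Under a two-sided Ricci bound, every limit of homologically area-minimizing currents of codimension two with bounded mass is minimizing. No regularity of $X$ is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

We study what happens to area-minimizing surfaces of codimension two when the ambient manifold degenerates, and we show that a lower bound on the Ricci curvature and on the volume makes the least area continuous.

Let $n\ge3$, and let $M_i$ be closed, connected, oriented Riemannian $n$-manifolds with
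\begin{equation}\label{eq:hyp}
\Ric_{M_i}\ge-(n-1),\qquad \inf_i\vol(M_i)>0,\qquad \sup_i\diam(M_i)<\infty,
\end{equation}
converging to a compact space $X$ in the Gromov--Hausdorff sense. We embed all these spaces isometrically in $\ell^\infty$, so that $M_i\to X$ in the Hausdorff distance.

For $A\subset\ell^\infty$, let $\I_k(A)$ be the group of integral $k$-currents, in the sense of \cite{AK}, with compact support in $A$. We write $\|T\|$ for the mass measure of $T$ and $\M(T)$ for its mass. In $M_i$ these are the classical integral currents, and $\M$ is the area counted with multiplicity. By \cite{MP}, after passing to a subsequence the currents $\cur{M_i}$ converge weakly to a cycle $\cur X\in\I_n(X)$ of multiplicity one. We assume this throughout.

Now fix a \v Cech cohomology class $c\in\check H^2(X;\Z)$. It extends to a neighborhood of $X$ in $\ell^\infty$, and two extensions agree on a smaller neighborhood. Thus it determines classes $c_i\in H^2(M_i;\Z)$ for large $i$. On open subsets of $\ell^\infty$, the homology of integral currents is singular homology \cite{Mit}. We say that a cycle $T\in\I_{n-2}(X)$ is \emph{dual to $c$} if it represents the cap product of $\cur X$ with $c$ in $H_{n-2}(N;\Z)$, for every sufficiently small open neighborhood $N$ of $X$. If $X$ is a smooth manifold, this is Poincar\'e duality. Finally, we set
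\[
\mathcal A_i(T):=\begin{cases}\M(T)&\text{if $T$ is a cycle in $M_i$ dual to $c_i$},\\+\infty&\text{otherwise},\end{cases}
\]
and we define $\mathcal A$ in the same way, with $X$ and $c$ in place of $M_i$ and $c_i$.

\subsection{Main result}

\begin{teo}\label{teo:main}
For every $c\in\check H^2(X;\Z)$, the functionals $\mathcal A_i$ $\Gamma$-converge to $\mathcal A$ with respect to the weak convergence of currents, and
\[
\lim_{i\to\infty}\min\mathcal A_i=\min\mathcal A<+\infty.
\]
If $T_i$ minimizes $\mathcal A_i$, then a subsequence converges to a minimizer $T$ of $\mathcal A$, and $\|T_i\|\to\|T\|$ along it.
\end{teo}

The theorem is the combination of the next two statements. The first is a short consequence of known results, and the second occupies most of the paper.

\begin{prop}[Lower bound]\label{prop:lower}
If $\sup_i\mathcal A_i(T_i)<\infty$, then a subsequence converges weakly to a cycle $T$ in $X$ that is dual to $c$, and $\M(T)\le\liminf\M(T_i)$ along it.
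\end{prop}

\begin{prop}[Upper bound]\label{prop:upper}
There are cycles in $X$ dual to $c$. Each such cycle $T$ is the weak limit of cycles $T_i$ in $M_i$, dual to $c_i$, with $\M(T_i)\to\M(T)$.
\end{prop}

The proof is local, and it also applies to minimizers that do not come from a class of $X$. Let $U\subset\ell^\infty$ be open, and let $Y$ be one of the spaces $M_i$ or $X$. A current $T\in\I_{n-2}(Y)$ is \emph{minimizing in $U$} if $\M(T)\le\M(T+\partial S)$ for every $S\in\I_{n-1}(Y\cap U)$. It \emph{bounds in $U$} if it agrees in $U$ with $\partial S$ for some $S\in\I_{n-1}(Y)$.

\begin{teo}\label{teo:local}
Let $T_i\in\I_{n-2}(M_i)$ be minimizing in $U$ and have no boundary in $U$. Suppose that $\M(T_i)+\M(\partial T_i)$ is bounded and that $T_i\to T$ weakly. Let $\mathcal E$ be the set of points of $U$ that have no neighborhood in which $T_i$ bounds for all large $i$. Then:
\begin{itemize}
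\item[(i)] $\mathcal E$ is contained in the singular set of $X$, and $\|T_i\|\to\|T\|$ in $U\setminus\mathcal E$;
\item[(ii)] if $\|T\|(\mathcal E)=0$, then $T$ is minimizing in $U$.
\end{itemize}
In particular, $T$ is minimizing in $U$ if the $T_i$ bound in $U$, or if $|\Ric_{M_i}|\le n-1$.
\end{teo}

In both theorems the competitors in $X$ are arbitrary integral currents. They may cross the singular set or lie inside it.

\begin{rem}
The set $\mathcal E$ cannot be omitted from (i). Let Ricci-flat Kummer surfaces converge to $T^4/\{\pm1\}$, and take an exceptional holomorphic sphere of area $a_i\to0$ with multiplicity $\lfloor1/a_i\rfloor$. These cycles are minimizing and converge weakly to zero, but their masses tend to one.
\end{rem}

\subsection{Motivation and related works}

Colding \cite{Col} and Cheeger--Colding \cite{CC97} proved that the volume is continuous under \eqref{eq:hyp}. One would like to know whether the same holds for the least volume of submanifolds. This is what allows one to study minimal surfaces by compactness and blow-up when only the Ricci curvature is controlled.

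For hypersurfaces the answer is known. Ambrosio--Honda \cite{AH} proved the stability of the total variation, and Ambrosio--Bru\`e--Semola \cite{ABS} that of perimeter minimizers. Ding \cite{Ding} proved the continuity of the volume of area-minimizing hypersurfaces along noncollapsing sequences. Such results underlie the regularity theory in \cite{Ding} and in Mondino--Semola \cite{MS}. See also \cite{Cuc} for the area of graphs. At the other extreme, curves can be moved between nearby length spaces by joining points with geodesics. To our knowledge the problem was open in all the intermediate dimensions, starting with surfaces in four-manifolds, even for Einstein metrics.

The tools used for hypersurfaces are the heat flow on functions and the Laplacian comparison for distance functions. Their counterparts in higher codimension involve more than the Ricci tensor. Nor can one push a competitor from $X$ to $M_i$: already in the Kummer example there are no continuous Gromov--Hausdorff approximations in this direction. The deformation theorem of Federer--Fleming \cite{FF} has metric versions, such as that of Basso--Wenger--Young \cite{BWY}, but these assume that small cycles can be filled. Here small cycles need not bound, and $X$ can have infinite topological type \cite{Men}.

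We replace the deformation theorem with a construction based on duality. A boundary of codimension two is recorded by its linking numbers with the triangles of a net, and it is rebuilt from these integers. The construction only uses cohomology in degrees at least $n-1$. The curvature enters through Theorem~\ref{teo:vanishing}, which says that $H^{n-1}_c(Y;\R)=0$ for every blow-up $Y$.

Several ingredients are classical. The cap products of Subsection~\ref{sbs:part} are a version for currents of Weil's proof of the de Rham theorem \cite{Weil}, and our chain homotopies come from the method of acyclic carriers. The proof of Theorem~\ref{teo:vanishing} is in the spirit of Federer's dimension reduction. The sharp constant in the upper bound is obtained with the blow-up method of Fonseca--M\"uller \cite{FM}. The orientability statement in Lemma~\ref{lem:top} is due to Honda \cite{Hon}; see also \cite{BBP}.

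\subsection{Future directions}

We do not settle the following two questions.
\begin{itemize}
\item[\textit{(Q1)}] Does Theorem~\ref{teo:local}(ii) hold without the assumption $\|T\|(\mathcal E)=0$? The only case left is that of a current that charges the singular stratum of codimension two, at points where the $T_i$ carry homology that disappears in the limit.
\item[\textit{(Q2)}] Does Theorem~\ref{teo:main} hold for cycles of dimension $k$ with $2\le k\le n-3$?
\end{itemize}

\bigskip\noindent
\textbf{Organization.} Section~\ref{sec:def} collects the facts on currents, limit spaces and cochains that we use. Section~\ref{sec:dual} contains the vanishing theorem, and the projection and filling estimates that follow from it. Section~\ref{sec:proof} proves the results stated above, and Section~\ref{sec:gen} comments on other settings. Two lemmas on partitions are proved in the Appendix.

\section{Definitions and notations}\label{sec:def}

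We write $B(x,r)$ for an open ball, $A^r$ for the closed $r$-neighborhood of $A$ in $\ell^\infty$, and $\omega_k$ for the volume of the unit ball of $\R^k$.

\subsection{Integral currents}

A sequence of integral currents is \emph{bounded} if the supports lie in a fixed compact set and $\M(T_i)+\M(\partial T_i)$ is bounded. Weak convergence \emph{in $U$} means convergence on the forms $f_0\,df_1\cdots df_k$ such that $\spt f_0$ is bounded and has positive distance from $U^c$. We use the following facts.

\begin{itemize}
\item[(C1)] A bounded sequence has a subsequence that converges weakly to an integral current. The mass of open sets is lower semicontinuous \cite{AK}.

\item[(C2)] If $G$ is integral, the slice $\slice_{x,t}G:=\partial(G\res B(x,t))-(\partial G)\res B(x,t)$ is integral for almost every $t$ and is supported in the sphere of radius $t$. Moreover $\int\|\slice_{x,t}G\|(A)\,dt\le\|G\|(A)$ for every Borel set $A$ \cite{AK}.

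\item[(C3)] If a bounded sequence $T_i$ tends weakly to zero, then $T_i=R_i+\partial Q_i$ with $R_i,Q_i$ integral and $\M(R_i)+\M(Q_i)\to0$. One can arrange that $\spt R_i\subset(\spt\partial T_i)^{\eps_i}$ and $\spt Q_i\subset(\spt T_i)^{\eps_i}$ with $\eps_i\to0$. In particular $R_i=0$ for cycles. This is \cite[Theorem~1.4]{Wen07}, applied first to $\partial T_i$ and then to $T_i-R_i$. The supports are controlled by taking minimal fillings, which satisfy a uniform lower density bound \cite{AK,Wen05}.

\item[(C4)] Let $T\in\I_k(X)$. At $\|T\|$-almost every $x$, the limit of $R^{-k}\|T\|(B(x,R))$ as $R\to0$ exists in $(0,\infty)$. Moreover, along any sequence of scales that gives a tangent cone $Y$ at $x$, the rescalings of $T$ subconverge to $\theta\,\iota_\#\cur{\R^k}$. Here $\theta\in\Z$, and $\iota$ is an isometric embedding of a $k$-dimensional normed space into $Y$ that sends $0$ to the base point. This follows from the representation of $T$ by bi-Lipschitz charts \cite[Theorem~4.5]{AK} and from metric differentiability \cite{Kir}.
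\end{itemize}

By (C3), weak convergence of bounded sequences is convergence in the flat distance. This justifies the diagonal arguments below.

\subsection{Ricci limit spaces}

Fix $v>0$. Let $\mathcal M$ be the class of closed, connected, oriented $n$-manifolds with $\Ric\ge-(n-1)$ and $\vol B(x,s)\ge vs^n$ for all $x$ and all $s\le1$. By the Bishop--Gromov inequality, we can choose $v$ so that all the $M_i$ belong to $\mathcal M$. If $M\in\mathcal M$ and $r\le1$, then the rescaled manifold $r^{-1}M$ is in $\mathcal M$. Unless stated otherwise, $C$ denotes a constant that depends only on $n$ and $v$.

Let $\mathcal L$ be the class of pointed limits of sequences $r_j^{-1}N_j$, with $N_j\in\mathcal M$ and $r_j\to0$. It is invariant under rescaling and change of base point. A sequence of pointed spaces is \emph{admissible} if it consists of elements of $\mathcal L$, or if it has the form $r_j^{-1}N_j$ above. Every admissible sequence subconverges to an element of $\mathcal L$.

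For $Y\in\mathcal L$ set $\vartheta(y,s):=\mathcal H^n(B(y,s))/(\omega_ns^n)$. A point is \emph{regular} if its tangent cone is $\R^n$, and \emph{singular} otherwise. We use the following facts.

\begin{itemize}
\item[(R1)] The measures $\mathcal H^n$ converge along noncollapsing sequences \cite{Col,CC97}. Each $Y\in\mathcal L$ is an $\mathrm{RCD}(0,n)$ space, and $\vartheta(y,s)$ is nonincreasing in $s$. We write $\vartheta(y)\le1$ for its limit as $s\to0$, and $\vartheta(Y)>0$ for its limit as $s\to\infty$, which does not depend on $y$.

\item[(R2)] If $\vartheta(y)=\vartheta(Y)$ for some $y$, as happens for tangent cones, then $Y=\R^n$ or $Y=\R^m\times C(\Sigma)$. In the second case $m\le n-2$, the metric cone $C(\Sigma)$ contains no line, and the points with $\vartheta(y)=\vartheta(Y)$ are those of $\R^m\times\{o\}$, where $o$ is the vertex. The space $\Sigma$ is a circle if $m=n-2$, and an $\mathrm{RCD}(n-m-2,n-m-1)$ space if $m\le n-3$ \cite{CC96,CC97,DG,Ket}.

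\item[(R3)] Each $Y\in\mathcal L$ contains a connected open set $\mathcal R$ that is a topological $n$-manifold, contains the regular points, and has a complement of Hausdorff dimension at most $n-2$ \cite{CC97,CC00,KM}.

\item[(R4)] The group $\pi_1(Y)$ is finite, and so is $\pi_1(\Sigma)$ if $m\le n-3$. Indeed, these spaces have simply connected universal covers \cite{Wang}, which satisfy the same RCD condition \cite{MW}. Anderson's volume argument \cite{And} gives $|\pi_1(Y)|\le1/\vartheta(Y)$, and the Bonnet--Myers theorem applies to $\Sigma$.

\item[(R5)] Let $Y_j\to Y$ be admissible, or let it be the sequence $M_i\to X$. Suppose that $y_j\to y$ with $y$ regular. For small $s$ and large $j$ there are open embeddings $u_j:B(y_j,s)\to\R^n$ that are uniformly Lipschitz, have uniformly H\"older inverses, and whose images contain a fixed ball around $u_j(y_j)=0$. This is the canonical Reifenberg theorem \cite{CJN}; it passes from manifolds to their limits.

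\item[(R6)] If $N_j\in\mathcal M$ converge to $Y$ in the pointed sense, then $\cur{N_j}$ subconverges locally to a cycle of multiplicity one on $Y$ \cite{MP,MoP}.
\end{itemize}

\subsection{Cochains}

A \emph{$k$-cochain of mesh $\rho$} on a metric space is a bounded function, with values in $\Z$ or $\R$, on the $(k+1)$-tuples of points of diameter less than $\rho$. We write $|e|$ for the supremum norm of $e$, and we restrict cochains to smaller meshes without comment. The coboundary is
\[
\delta e(y_0,\dots,y_{k+1}):=\sum_j(-1)^je(y_0,\dots,\widehat{y_j},\dots,y_{k+1}).
\]
We say that $e$ is \emph{supported in $A$} if it vanishes on the tuples that have no entry in $A$.

If $e$ is a $k$-cocycle and the maps $\varphi,\varphi'$ are sufficiently close compared with its mesh, then the prism formula gives
\begin{equation}\label{eq:prism}
\varphi'^*e-\varphi^*e=\delta a,\qquad
a(y_0,\dots,y_{k-1}):=\sum_j(-1)^je(\varphi y_0,\dots,\varphi y_j,\varphi'y_j,\dots,\varphi'y_{k-1}).
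\end{equation}
The maps need not be continuous, and $|a|\le k|e|$.

On a proper space $Y$, the cochains with bounded support compute the Alexander--Spanier cohomology $H^*_c(Y)$ in the direct limit $\rho\to0$ \cite[Chapter~6]{Spa}. Requiring cochains to be bounded makes no difference: apply \eqref{eq:prism} to a nearest point map onto a fine locally finite net.

\subsection{Partitions and cap products}\label{sbs:part}

Let $M\in\mathcal M$ be embedded in $\ell^\infty$, and let $0<h<1$. Take a maximal $h$-separated set $\{x_a\}\subset M$ and radii $t_a\in(2h,3h)$. The balls $B(x_a,t_a)$ cover $M^h$. We call the partition of $M^h$ that they generate an \emph{$h$-partition}, and its elements \emph{cells}. Cells have diameter at most $6h$, and a ball of radius $\lambda h$ meets at most $C(\lambda)$ of them. We label each cell $V$ with a point $pV\in M$ within distance $6h$ of all its points.

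The \emph{pieces} of a current $S$ in $M^h$ are defined, for $k\le\dim S$, by
\[
S_{V_0}:=S\res V_0,\qquad S_{V_0\dots V_k}:=(\partial S_{V_0\dots V_{k-1}})\res V_k.
\]
A piece is supported in $\overline V_0\cap\dots\cap\overline V_k$. The next lemma shows that the definition makes sense for a good choice of the radii.

\begin{lemma}\label{lem:part}
Let $\mathcal F$ be a family of at most five nonzero integral currents in $M^h$ that contains their nonzero boundaries. There is an $h$-partition for which all the pieces of each $S\in\mathcal F$ are integral and
\begin{equation}\label{eq:pieces}
\M(S_{V_0\dots V_k})\le Ch^{-k}\big(\|S\|+h\|\partial S\|\big)(V_0^{Ch}).
\end{equation}
Given a $2h$-partition obtained in this way for a family containing $\mathcal F$, one can also require \eqref{eq:pieces} for the common refinement of the two partitions.
\end{lemma}

For a $k$-cochain $e$ on $M$ of mesh at least $20h$ we set
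\[
S\frown e:=\sum e(pV_0,\dots,pV_k)\,S_{V_0\dots V_k},\qquad\text{and}\qquad
\langle S,e\rangle:=(S\frown e)(1)\quad\text{if }k=\dim S.
\]
If $e$ is integer valued, then $S\frown e$ is an integral current and $\langle S,e\rangle\in\Z$.

Summing $S_{V_0\dots V_{k+1}}$ over $V_0$ gives $(\partial S)_{V_1\dots V_{k+1}}$. Summing over $V_{k+1}$ gives $\partial S_{V_0\dots V_k}$. Summing over an intermediate cell gives zero, because $\partial\partial=0$. Therefore
\begin{equation}\label{eq:leibniz}
S\frown\delta e=\partial S\frown e+(-1)^{k+1}\partial(S\frown e),
\end{equation}
and in particular $\langle S,\delta e\rangle=\langle\partial S,e\rangle$ when $\dim S=k+1$. This computation is formal, so it also applies when $e$ takes values in a vector space.

These operations agree with the topological ones.

\begin{lemma}\label{lem:weil}
Suppose that $\cur M\in\mathcal F$. If $\gamma$ is an integer cocycle, then $\cur M\frown\gamma$ is a cycle Poincar\'e dual to the class of $\gamma$. If $e$ is an integer or real $n$-cocycle, then $\langle\cur M,e\rangle$ is the value $\int e$ of its class on the fundamental class of $M$.
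\end{lemma}

Lemmas~\ref{lem:part} and~\ref{lem:weil} are proved in the Appendix. We also need to recover the action of a cycle on forms from its pieces.

\begin{lemma}\label{lem:forms}
Let $T$ be a $k$-cycle, $k\ge1$, whose pieces are integral and satisfy $\M(T_{V_0\dots V_j})\le\Lambda h^{-j}\mu(V_0^{\Lambda h})$ for some measure $\mu$. For each cell choose a point $y_V\in V^{\Lambda h}$. If $f_0,\dots,f_k$ are $1$-Lipschitz, then
\[
\Big|\,T(f_0\,df_1\cdots df_k)-\frac1{(k+1)!}\sum\det\big(f_l(y_{V_m})\big)_{l,m}\,T_{V_0\dots V_k}(1)\Big|\le Ch\,\mu\big((\spt f_0)^{Ch}\big),
\]
where $C$ depends also on $\Lambda$.
\end{lemma}

\begin{proof}
Let $\bar f_l$ be equal to $f_l(y_V)$ on $V$. Set $T^0:=T$ and $T^{j+1}:=\partial(T^j\res\bar f_j)$, so that
\[
T^j\res V_j=\sum_{V_0,\dots,V_{j-1}}f_0(y_{V_0})\cdots f_{j-1}(y_{V_{j-1}})\,T_{V_0\dots V_j}.
\]
Each $T^j$ is a cycle, so these currents do not change when we subtract constants from the $f_l$. Subtracting the values at $y_{V_j}$, we get $\|T^j\|(V_j)\le C\mu(V_j^{Ch})$.

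Let $I_j:=T^j(f_j\,df_{j+1}\cdots df_k)$ for $j\le k$, and $I_{k+1}:=T^k(\bar f_k)$. By the definition of the boundary,
\[
I_{j+1}-I_j=T^j\big((\bar f_j-f_j)\,df_{j+1}\cdots df_k\big).
\]
For any fixed $l$, only the part of $T^j$ in $(\spt f_l)^{Ch}$ contributes to the right-hand side. Hence
\[
\Big|\,T(f_0\,df_1\cdots df_k)-\sum f_0(y_{V_0})\cdots f_k(y_{V_k})\,T_{V_0\dots V_k}(1)\Big|\le Ch\,\mu\big((\spt f_l)^{Ch}\big).
\]
Since $T$ is a cycle, the first term is alternating in all of $f_0,\dots,f_k$. We conclude by antisymmetrizing.
\end{proof}

\section{Duality and projection of boundaries}\label{sec:dual}

\subsection{Cohomology of the blow-ups}

Given an admissible sequence $(Y_j,y_j)\to(Y,y)$, let $\psi_j:Y_j\to Y$ and $\varphi_j:Y\to Y_j$ be almost inverse Gromov--Hausdorff approximations, defined on larger and larger balls. If $e$ is a cochain on $Y$ with bounded support, then for large $j$ the pull-back $\psi_j^*e$, extended by zero, is a cochain on $Y_j$ of half the mesh. This operation commutes with $\delta$.

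\begin{lemma}\label{lem:top}
Let $Y\in\mathcal L$. Then $H_c^k(Y)=0$ for $k>n$, the manifold $\mathcal R$ is orientable, and $H^n_c(Y;\Z)=H^n_c(\mathcal R;\Z)\cong\Z$. If $Y_j\to Y$ is admissible and $e$ represents a generator, then so does $\psi_j^*e$ for large $j$.
\end{lemma}

\begin{proof}
The closed set $Y\setminus\mathcal R$ has covering dimension at most $n-2$. The long exact sequence gives $H^k_c(Y)=H^k_c(\mathcal R)$ for $k\ge n$. So $H^n_c(Y;\Z)$ is $\Z$ or $\Z/2$, according to whether $\mathcal R$ is orientable, and it is generated in any chart.

Take the charts $u_j$ of (R5) at a regular point. Along a subsequence they converge to a chart $u$ of $Y$. Let $g$ represent a generator of $H^n_c(\R^n;\Z)$ and have small support around $0$. Then $u^*g$ and $u_j^*g$ represent generators on $Y$ and $Y_j$. By \eqref{eq:prism}, $\psi_j^*u^*g$ is cohomologous to $u_j^*g$ for large $j$. This proves the last claim. If the $Y_j$ are oriented manifolds, then $u_j^*g$ has infinite order, so $2u^*g$ is not a coboundary.
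\end{proof}

We choose an orientation on each $Y\in\mathcal L$ and write $\int e$ for the class of an $n$-cocycle in $\Z$ or $\R$.

\begin{lemma}\label{lem:compact}
Let $(Y_j,y_j)\to(Y,y)$ be admissible, and let $0<\rho<1$. Consider either
\begin{itemize}
\item[(a)] integer or real cocycles of degree $k=n$ with $\int e=0$, or
\item[(b)] real cocycles of a degree $k$ such that $H^k_c(Y;\R)=0$.
\end{itemize}
There is $L$ such that, for large $j$, every such cocycle $e$ on $Y_j$, of mesh $\rho$ and supported in $B(y_j,1)$, is equal to $\delta a$. Here $a$ has the same coefficients as $e$, mesh $1/L$, support in $B(y_j,L)$, and $|a|\le L|e|$.
\end{lemma}

\begin{proof}
Let $F\subset Y$ be locally finite, and let $q:Y\to F$ move points by at most $\rho/10$. Let $\Gamma$ be the group of $k$-cocycles on $F$ of mesh $\rho/2$ supported in $B(y,2)$. It is a lattice or a vector space of finite rank. Let $\Gamma_0$ be the kernel of the map $g\mapsto[q^*g]\in H^k_c(Y)$. Fix a basis $g_l$ of $\Gamma_0$, and cochains $a_l$ with bounded support such that $q^*g_l=\delta a_l$.

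Given $e$, the restriction $g$ of $\varphi_j^*e$ to $F$ lies in $\Gamma$, and $|g|\le|e|$. By \eqref{eq:prism} we have $e-\psi_j^*q^*g=\delta a'$, where $a'$ has mesh $\rho/8$, support in $B(y_j,3)$, and $|a'|\le k|e|$.

In case (b) we have $\Gamma=\Gamma_0$. In case (a), Lemma~\ref{lem:top} applied to a basis of $\Gamma$ shows that $\int\psi_j^*q^*g=\pm\int q^*g$ on all of $\Gamma$ for large $j$. So in both cases $g\in\Gamma_0$. Write $g=\sum m_lg_l$. The coefficients are bounded by a fixed multiple of $|e|$, and we take $a:=a'+\sum m_l\psi_j^*a_l$.
\end{proof}

The following notion replaces the Poincar\'e duals of points, segments and triangles. We extend $\sigma\mapsto e_\sigma$ linearly to formal sums of tuples.

\begin{defn}
A \emph{dual system} of depth $m\in\{1,2\}$, scale $r$ and constant $L$ assigns a cochain $e_\sigma$ of degree $n-j$ to each tuple $\sigma=(y_0,\dots,y_j)$ with $j\le m$ and $\diam\sigma<r$. The cochain $e_\sigma$ has mesh $r/L$ and support in $B(y_0,Lr)$, satisfies $|e_\sigma|\le L$, and is integer valued if $j\le1$. Moreover
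\[
\delta e_y=0,\qquad\int e_y=1,\qquad\delta e_\sigma=e_{\partial\sigma}\quad\text{for }j\ge1.
\]
\end{defn}

There is $L_1=L_1(n,v)$ such that every $Y\in\mathcal L$ has dual systems of depth one and constant $L_1$ at all scales. Indeed, arguing by contradiction with Lemma~\ref{lem:top}, we find the $e_y$ with uniform constants. In the same way, the constant of Lemma~\ref{lem:compact}(a) is uniform on $\mathcal L$. Applying it to $e_{y'}-e_y$, after rescaling, gives $e_{yy'}$.

\begin{teo}\label{teo:vanishing}
For every $Y\in\mathcal L$ we have $H^{n-1}_c(Y;\R)=0$.
\end{teo}

\begin{proof}
All coefficients are real. Set $\rho_0:=1/(L_1(L_1+1))$. Call a ball $B(y,s)\subset Y$ \emph{bad} if it supports an $(n-1)$-cocycle of mesh $\rho_0s$ whose class in $H_c^{n-1}(Y)$ is nonzero. Call a point \emph{bad} if each of its neighborhoods contains a bad ball.

\smallskip
\emph{Step 1.} Suppose that $U\subset Y$ is open and connected, has finite fundamental group and contains no bad point, and that $\dim(Y\setminus U)\le n-2$. We claim that $H_c^{n-1}(Y)=0$.

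The complement of the oriented manifold $U\cap\mathcal R$ has dimension at most $n-2$, so $H_c^{n-1}(U\cap\mathcal R)\to H^{n-1}_c(Y)$ is onto. It is therefore enough to show that the Poincar\'e dual of a loop $\gamma$ in $U\cap\mathcal R$ vanishes in $H^{n-1}_c(Y)$. After replacing $\gamma$ with a multiple, we can extend it to a continuous map of the disk into $U$.

Take a dual system of depth one at a small scale $r$. Triangulate the disk so that the image of each triangle has diameter less than $r$. The images of the vertices give a chain of triples $\sum\pm\tau$, whose boundary $\gamma_r$ is a polygon inscribed in $\gamma$. Thus $e_{\gamma_r}=\sum\pm e_{\partial\tau}$. Each $e_{\partial\tau}$ is a cocycle of mesh $r/L_1$, supported in a ball of radius $(L_1+1)r$ centered on the image of the disk. This image is compact and has no bad point. Hence for small $r$ none of these balls is bad, and $[e_{\gamma_r}]=0$ in $H^{n-1}_c(Y)$.

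On the other hand, for small $r$ the cocycle $e_{\gamma_r}$ is Poincar\'e dual to $\pm\gamma$ in $U\cap\mathcal R$. To see this, take cap products with a locally finite fundamental cycle made of singular simplices smaller than the mesh. Then $e_y$ gives a $0$-chain of total weight one near $y$. The cochain $e_{yy'}$ gives a $1$-chain near $y$ whose boundary is, up to a fixed sign, the difference of the two $0$-chains. Each of these chains lies in a small coordinate ball, so their sum is homologous to $\pm\gamma$. This proves the claim.

\smallskip
\emph{Step 2.} Suppose that the class $\mathcal B:=\{Y\in\mathcal L:H^{n-1}_c(Y)\ne0\}$ is not empty. By (R4) and Step 1 with $U=Y$, each $Y\in\mathcal B$ contains a bad ball. By Lemma~\ref{lem:compact}(b), if the balls $B(y_j,s_j)\subset Y_j$ are bad, then every limit of $(s_j^{-1}Y_j,y_j)$ belongs to $\mathcal B$. By (R1), the quantity $\vartheta(Y)$ is scale invariant and upper semicontinuous. Hence it attains its maximum on $\mathcal B$, at some space $Y$.

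Let $y$ be a bad point of $Y$, which exists by Step 1. Take bad balls $B(y_j,s_j)$ with $y_j\to y$ and $s_j\to0$, and let $Y'\in\mathcal B$ be a limit of $(s_j^{-1}Y,y_j)$. For fixed $R$ and $s$ and for large $j$ we have $\vartheta(y_j,Rs_j)\ge\vartheta(y_j,s)$, and the right-hand side tends to $\vartheta(y,s)$. Therefore
\[
\vartheta(y)\le\vartheta(Y')\le\vartheta(Y)\le\vartheta(y).
\]
So (R2) applies. Since $Y\in\mathcal B$, it is not homeomorphic to $\R^n$. Hence $Y=\R^m\times C(\Sigma)$ with $m\le n-3$, and all bad points lie in $\R^m\times\{o\}$. The complement $U$ of this set is homotopy equivalent to $\Sigma$, so it is connected and has finite fundamental group. Step 1 gives $H^{n-1}_c(Y)=0$, a contradiction.
\end{proof}

Lemma~\ref{lem:compact} now applies in every degree $k\ge n-1$. Arguing by contradiction once more, we obtain a statement on manifolds.

\begin{cor}\label{cor:primitive}
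For $0<\rho<1$ and $k\ge n-1$ there is $L=L(n,v,\rho,k)$ with the following property. Let $M\in\mathcal M$ and $r\le1/L$. Let $e$ be a real $k$-cocycle on $M$ of mesh $\rho r$, supported in $B(y,r)$, with $\int e=0$ if $k=n$. Then $e=\delta a$, where $a$ has mesh $r/L$, support in $B(y,Lr)$, and $|a|\le L|e|$. If $k=n$ and $e$ is integer valued, then $a$ can be taken integer valued.

Consequently, there is $L_2=L_2(n,v)$ such that every $M\in\mathcal M$ has a dual system of depth two and constant $L_2$ at each scale $r\le1/L_2$.
\end{cor}

For the last assertion one takes the $e_y$ from Lemma~\ref{lem:top} as before, and then solves $\delta e_\sigma=e_{\partial\sigma}$ for pairs and for triples. Note that the mesh and the support of the primitive $a$ do not depend on $|e|$.

\subsection{Projection of boundaries}

The next result takes the place of a Lipschitz retraction of a neighborhood of $M$ onto $M$.

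\begin{prop}\label{prop:proj}
There are $r_0,\kappa,C>0$, depending only on $n$ and $v$, with the following property. Let $M\in\mathcal M$ be embedded in $\ell^\infty$, let $r\le r_0$, let $S\in\I_{n-1}(M^{\kappa r})$, and set $T:=\partial S$. Then there is $S'\in\I_{n-1}(M)$ such that, with $T':=\partial S'$,
\begin{gather}
\|S'\|(A)\le C\big(\|S\|+r\|T\|\big)(A^{Cr}),\qquad\|T'\|(A)\le C\|T\|(A^{Cr}),\label{eq:projmass}\\
\big|(T'-T)(f_0\,df_1\cdots df_{n-2})\big|\le Cr\,\|T\|\big((\spt f_0)^{Cr}\big),\label{eq:projweak}
\end{gather}
for all Borel sets $A$ and all $1$-Lipschitz functions $f_0,\dots,f_{n-2}$.
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Take a dual system of depth two and scale $r$ on $M$. Set $h:=\kappa r$, where $\kappa\le1/(100L_2)$ is fixed in Step 3. Apply Lemma~\ref{lem:part} to a family that contains $\cur M$, $S$ and $T$. Define cochains of mesh $r$ on $M$ by
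\[
z_S(y_0,y_1):=\langle S,e_{y_0y_1}\rangle,\qquad z_T(y_0,y_1,y_2):=\langle T,e_{y_0y_1y_2}\rangle.
\]
The first is integer valued. By \eqref{eq:leibniz},
\[
\delta z_S(\sigma)=\langle S,e_{\partial\sigma}\rangle=\langle S,\delta e_\sigma\rangle=z_T(\sigma).
\]
Thus $z_T$ is integer valued too, although $e_\sigma$ is not. We set
\[
S':=-\cur M\frown z_S,\qquad T':=-\cur M\frown z_T.
\]
These are integral currents in $M$, and $\partial S'=T'$ by \eqref{eq:leibniz}. From \eqref{eq:pieces} we get $\M(\cur M_{V_0\dots V_j})\le Cr^{n-j}$ and
\[
|z_S(y_0,y_1)|\le Cr^{1-n}\big(\|S\|+r\|T\|\big)(B(y_0,Cr)),\qquad
|z_T(y_0,y_1,y_2)|\le Cr^{2-n}\|T\|(B(y_0,Cr)).
\]
Summing over the cells gives \eqref{eq:projmass}. The same estimates show that $T'$, as well as $T$, satisfies the assumption of Lemma~\ref{lem:forms} with $\mu=\|T\|$.

\smallskip
\emph{Step 2: the adjoint map.} Let $K$ be the simplicial complex whose vertices form a maximal $r$-separated subset of $M$, and whose simplices are the sets of vertices of diameter less than $3r$. Each vertex lies in at most $C$ simplices. Let $q$ be a nearest point map from $M$ to the vertices. We identify a real alternating cochain $\phi$ of $K$ with the cochain $q^*\phi$ on $M$, which has mesh $r$.

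Let $\epsilon_0:=1$ and $\epsilon_1=\epsilon_2:=-1$. For $\phi$ of degree $n-j$, with $j\in\{0,1,2\}$, set
\[
G\phi:=\epsilon_j\sum\big\langle\cur M_{V_0\dots V_j},\phi\big\rangle\,e_{pV_0\dots pV_j}.
\]
Set $G\phi:=0$ if $\deg\phi>n$. Directly from the definitions,
\begin{equation}\label{eq:adjoint}
\langle T',\phi\rangle=\langle T,G\phi\rangle\quad\text{if }\deg\phi=n-2,\qquad
\int G\phi=\langle\cur M,\phi\rangle\quad\text{if }\deg\phi=n.
\end{equation}
Moreover $\delta G=G\delta$. For $j=0$ both sides vanish. For $j\ge1$ we use $\delta e_\sigma=e_{\partial\sigma}$, formula \eqref{eq:leibniz}, and $(-1)^j\epsilon_j=\epsilon_{j-1}$ to get
\[
\delta G\phi=(-1)^j\epsilon_j\sum\big\langle\partial\cur M_{V_0\dots V_{j-1}},\phi\big\rangle\,e_{pV_0\dots pV_{j-1}}=G\delta\phi.
\]

\smallskip
\emph{Step 3: a local homotopy.} We construct a linear map $H$, from cochains of $K$ of degree $k\ge n-1$ to cochains on $M$ of degree $k-1$, such that
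\begin{equation}\label{eq:homotopy}
\delta H\phi=G\phi-\phi-H\delta\phi.
\end{equation}
We define it on the indicator $\phi$ of each simplex, with a fixed orientation, by descending induction on $k$, starting from $k=\dim K\le C$.

By the previous step of the induction, the right-hand side of \eqref{eq:homotopy} is a cocycle supported near the simplex. If $k\ne n$, Corollary~\ref{cor:primitive} provides $H\phi$. When $k=n+1$ we then subtract from $H\phi$ a multiple of $e_y$, with $y$ a vertex of the simplex, so that $\langle\cur M,H\phi\rangle=0$. When $k=n$, this normalization, \eqref{eq:adjoint} and Lemma~\ref{lem:weil} show that the right-hand side has integral zero. So the corollary applies in this case too.

The cochains $G\phi-\phi$ have mesh $r/L_2$, and their supports are controlled independently of $\kappa$. In Corollary~\ref{cor:primitive} the mesh and the support of the primitive do not depend on the size of the cocycle. Hence there is $L_3(n,v)$, independent of $\kappa$, such that $H\phi$ has mesh $r/L_3$ and support within $L_3r$ of the simplex, provided $r_0$ is small. We fix $\kappa\le1/(100L_3)$, so that all the pairings above are defined. Then $|H\phi|\le C$ for every indicator $\phi$.

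\smallskip
\emph{Step 4: conclusion.} Consider the alternating cochain
\[
\phi(y_0,\dots,y_{n-2}):=\frac1{(n-1)!}\det\big(f_l(y_m)\big)_{l,m}.
\]
Its coboundary is the analogous determinant with an additional row of ones. Subtracting the first column from the others, we see that $|\delta\phi|\le Cr^{n-1}$. Hence $|H\delta\phi|\le Cr^{n-1}$, and $H\delta\phi$ is supported in $(\spt f_0)^{Cr}$. By \eqref{eq:adjoint}, \eqref{eq:homotopy} and $T=\partial S$,
\[
\langle T'-T,\phi\rangle=\langle T,G\phi-\phi\rangle=\langle S,G\delta\phi-\delta\phi\rangle=\langle S,\delta H\delta\phi\rangle=\langle T,H\delta\phi\rangle.
\]
By \eqref{eq:pieces}, the last term is at most $Cr\|T\|((\spt f_0)^{Cr})$ in absolute value. Lemma~\ref{lem:forms}, applied to $T$ and $T'$ with $y_V:=q(pV)$, now gives \eqref{eq:projweak}.
\end{proof}

\subsection{Small fillings}

We now compare the projections at consecutive scales. This shows that a boundary of $M$ that has a small filling near $M$ also has a small filling in $M$. We decrease $\kappa$ and $r_0$ if necessary.

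\begin{prop}\label{prop:fill}
Let $M\in\mathcal M$, let $r\le r_0$, and let $T=\partial S$ with $S\in\I_{n-1}(M)$. Let $\Omega\subset\ell^\infty$ be open, and suppose that $Q\in\I_{n-1}(M^{\kappa r})$ satisfies $\partial Q=T$ in $\Omega^{Cr}$. Then there is $W\in\I_{n-1}(M)$ with $\partial W=T$ in $\Omega$ and
\[
\|W\|(\Omega)\le C\,\M(Q)+Cr\,\|T\|(\Omega^{Cr}).
\]
\end{prop}

\begin{proof}
Let $r_j:=2^{-j}r$. Choose dual systems $e^j$ of depth two at scale $r_j$. By Lemma~\ref{lem:part}, choose $\kappa r_j$-partitions one after the other, so that \eqref{eq:pieces} holds for $\cur M,S,T$ on each partition and on the common refinement of consecutive ones. For $j=0$ we include $Q$ and $\partial Q$ in the family. Let $T'_j$ be the projection of $T$ at scale $r_j$, and let $Q'$ be the projection of $Q$ at scale $r$. The construction is local, so $\partial Q'=T'_0$ in $\Omega$.

Fix $j$. For $l\in\{j,j+1\}$, let $p_l:M\to M$ send each point to the label of its cell in the $l$-th partition, and set $\tilde e^{\,l}_\sigma:=p_l^*e^l_{p_l\sigma}$. These are two dual systems of scale $r_j/4$, with a constant independent of $\kappa$. We compute all cap products on the common refinement of the two partitions of $M$, labelling each cell with one of its own points. Summing the pieces over the subcells of given cells, we see that
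\[
T_l'=-\cur M\frown\tilde z^{\,l},\qquad\text{where }\ \tilde z^{\,l}(\sigma):=\langle T,\tilde e^{\,l}_\sigma\rangle.
\]

By Corollary~\ref{cor:primitive} there are integer cochains $a_y$ and real cochains $a_{yy'}$ with
\[
\delta a_y=\tilde e^{\,j}_y-\tilde e^{\,j+1}_y,\qquad
\delta a_{yy'}=\tilde e^{\,j}_{yy'}-\tilde e^{\,j+1}_{yy'}-a_{y'}+a_y.
\]
They are bounded by $C$ and supported in $B(y,Cr_j)$. Their mesh is a multiple of $r_j$ that does not depend on $\kappa$, so it exceeds $20\kappa r_j$ if $\kappa$ is small. Set
\[
w(y,y'):=\langle T,a_{yy'}\rangle=\langle S,\delta a_{yy'}\rangle.
\]
The first expression gives $|w(y,y')|\le Cr_j^{2-n}\|T\|(B(y,Cr_j))$. The second shows that $w$ is integer valued and that $\delta w=\tilde z^{\,j}-\tilde z^{\,j+1}$. Hence $W_j:=-\cur M\frown w$ is integral, and
\[
\partial W_j=T'_j-T'_{j+1},\qquad\|W_j\|(A)\le Cr_j\|T\|(A^{Cr_j}).
\]

The series $\sum_jW_j$ converges in mass. By \eqref{eq:projweak} we have $T'_j\to T$, so the sum has boundary $T'_0-T$ and is an integral current. We take $W:=Q'-\sum_jW_j$, and we estimate $Q'$ by \eqref{eq:projmass}.
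\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Lower bound (proof of Proposition~\ref{prop:lower})}

By (C1), a subsequence converges to a cycle $T\in\I_{n-2}(X)$ with $\M(T)\le\liminf\M(T_i)$. Let $N$ be an open neighborhood of $X$ to which $c$ extends. For large $i$, naturality shows that $T_i$ represents the cap product of $\cur{M_i}$ with $c$ in $H_{n-2}(N;\Z)$. By (C3), for large $i$ the cycles $T_i$ and $T$ are homologous in $N$, and so are $\cur{M_i}$ and $\cur X$. Hence $T$ is dual to $c$.\qed

\subsection{Upper bound (proof of Proposition~\ref{prop:upper})}

Proposition~\ref{prop:proj} produces approximating cycles whose mass is too large by a constant factor. The following local statement removes the excess.

\begin{prop}\label{prop:excess}
Let $T_i\in\I_{n-2}(M_i)$ be a bounded sequence, with $T_i\to T$ and $\|T_i\|\to\nu$ weakly. Let $U\subset\ell^\infty$ be open, and suppose that each point of $U$ has a neighborhood in which $T_i$ bounds for all large $i$. Then for every $\eps>0$ there are $W_i\in\I_{n-1}(M_i\cap U)$ such that, along a subsequence,
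\[
\limsup_{i\to\infty}\M(W_i)\le\eps,\qquad
\limsup_{i\to\infty}\M(T_i+\partial W_i)\le\|T\|(U)+\nu(U^c)+\eps.
\]
\end{prop}

We first deduce the upper bound from it.

\begin{proof}[Proof of Proposition~\ref{prop:upper} and Theorem~\ref{teo:main}]
Represent $c$ by an integer cocycle $\gamma$ on $X$. For large $i$, its pull-back $\gamma_i$ under a nearest point map $M_i\to X$ represents $c_i$. By Lemmas~\ref{lem:part} and~\ref{lem:weil}, used at a fixed small scale, the cycles $T_i^0:=\cur{M_i}\frown\gamma_i$ are dual to $c_i$ and have bounded mass. By Proposition~\ref{prop:lower}, a subsequence converges to a cycle $T^0$ dual to $c$. This proves the first assertion.

Let $T$ be dual to $c$. It suffices to construct the $T_i$ along a subsequence of an arbitrary subsequence, so we may assume that $T_i^0\to T^0$. The cycle $T-T^0$ is a boundary in every neighborhood of $X$. We apply Proposition~\ref{prop:proj} at scales $r_i\to0$ that decrease slowly enough. This gives boundaries $Z_i$ in $M_i$, of bounded mass, with $Z_i\to T-T^0$. So the cycles $T_i^0+Z_i$ are dual to $c_i$ and converge to $T$.

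Let $x\in X$, and let $K$ be a closed ball around $x$ contained in a neighborhood to which $c$ extends. Since $K$ is contractible, $c_i$ vanishes on $M_i\cap K$. By duality, $T_i^0+Z_i$ is zero in
\[
H_{n-2}(M_i,M_i\setminus K)\cong\check H^2(M_i\cap K),
\]
so it bounds in the interior of $K$. We can therefore apply Proposition~\ref{prop:excess} with $U=\ell^\infty$. Letting $\eps\to0$ along a diagonal sequence proves Proposition~\ref{prop:upper}.

Together with Proposition~\ref{prop:lower}, this gives the $\Gamma$-convergence and the convergence of minima and minimizers. The mass measures converge because the total masses converge and the mass of open sets is lower semicontinuous.
\end{proof}

The proof of Proposition~\ref{prop:excess} requires two lemmas. In both, $N_i\in\mathcal M$ are embedded in $\ell^\infty$ in such a way that bounded subsets of $\bigcup_iN_i$ are precompact, and $B_t$ denotes the ball of radius $t$ around a fixed point.

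\begin{lemma}[Gluing]\label{lem:glue}
Let $0<\rho_1<\rho_2<\rho$. Suppose that $Z_i\in\I_{n-2}(N_i)$ bound in $B_\rho$, have bounded mass in $B_\rho$, and tend weakly to zero in $B_\rho$. Then there are $t_i\in(\rho_1,\rho_2)$ and $W_i\in\I_{n-1}(N_i\cap\overline B_{t_i})$ with
\[
\M(W_i)\to0,\qquad\M(\partial W_i-Z_i\res B_{t_i})\to0.
\]
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence of an arbitrary subsequence. By (C2) and Fatou's lemma, we can find $s\in(\rho_2,\rho)$ such that the sequence $Z_i\res B_s$ is bounded and the limit of the measures $\|Z_i\|$ does not charge $\partial B_s$. Then $Z_i\res B_s\to0$ weakly. By (C3), $Z_i\res B_s=R_i+\partial Q_i$ with $\M(Q_i)\to0$. Here $R_i$ is supported within $o(1)$ of $\partial B_s$, and $Q_i$ within $o(1)$ of $N_i$.

Apply Proposition~\ref{prop:fill} with $\Omega=B_{\rho_2}$ to a boundary that agrees with $Z_i$ in $B_\rho$, at scales $r_i\to0$ that decrease slowly enough. We obtain $\widetilde W_i$ with $\partial\widetilde W_i=Z_i$ in $B_{\rho_2}$ and $\|\widetilde W_i\|(B_{\rho_2})\to0$. By (C2) there are $t_i\in(\rho_1,\rho_2)$ at which the slices of $\widetilde W_i$ are integral and have mass tending to zero. Take $W_i:=\widetilde W_i\res B_{t_i}$.
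\end{proof}

\begin{lemma}[The flat case]\label{lem:flat}
Suppose that $N_i$ converges, locally in the Hausdorff sense, to $Y=\R^{n-2}\times C(\Sigma)$, where $\Sigma$ is a circle. Center the balls at $(0,o)$, and let $P:=\cur{\R^{n-2}\times\{o\}}$. Along a subsequence there are boundaries $P_i$ in $N_i$, of bounded mass in $B_3$, such that $P_i\to P$ and $\|P_i\|\to\|P\|$ in $B_3$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Choose a flat convex disk $\Delta\subset B(o,\eta)\setminus\{o\}$, and a bi-Lipschitz homeomorphism $w:C(\Sigma)\to\R^2$ that is an isometry on $\Delta$. Regard $w$ as a map on $Y$. Let $\Delta'$ be a smaller concentric disk. Using McShane's extension and a cut-off, extend $w$ to a Lipschitz map on $\ell^\infty$ whose two components are $1$-Lipschitz near $\R^{n-2}\times\Delta'$. Let $\square$ be a closed square in the interior of $w(\Delta')$.

For almost every $y\in\square$, the slice $P_{i,y}$ of $\cur{N_i}$ by $\{w=y\}$ is integral. It is a boundary, since it bounds the slice over a half-line. For large $i$ the Jacobian of $w$ is at most one on $N_i\cap B_3\cap w^{-1}(\square)$. The coarea formula and (R1) give
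\[
\limsup_{i\to\infty}\int_\square\|P_{i,y}\|(B_3)\,dy\le\mathcal H^n\big(Y\cap\overline B_3\cap w^{-1}(\square)\big)\le|\square|\,\|P\|(B_3).
\]
Choose generic points $y_i\in\square$ with $\limsup\|P_{i,y_i}\|(B_3)\le\|P\|(B_3)$. Along a subsequence, $y_i\to y$ and $P_{i,y_i}$ converges in $B_3$ to a cycle supported in the plane $Y\cap w^{-1}(y)$. By the constancy theorem, the limit is a multiple of this plane.

The multiplicity is $\pm1$. To see this, extend the coordinates $x$ of $\R^{n-2}$ to Lipschitz functions on $\ell^\infty$, and let $\alpha:=\chi\,\psi(x)\,dx_1\cdots dx_{n-2}$. Here $\psi$ is supported in the unit ball and has integral one, and the cut-off $\chi$ is equal to one on $B_2$ and is supported in $B_{5/2}$. For large $i$ the form $\alpha$ is closed on $N_i\cap w^{-1}(\square)$. Almost any two slices $P_{i,y}$ are homologous in this set, so $P_{i,y}(\alpha)$ is almost everywhere equal to its average over $\square$. That average is
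\[
|\square|^{-1}\big(\cur{N_i}\res w^{-1}(\square)\big)(dw_1\,dw_2\,\alpha),
\]
which tends to $\pm1$ by (R6).

The limit plane is within $\eta$ of $\spt P$. Adjusting signs and letting $\eta\to0$ along a diagonal sequence, we get $P_i\to P$ in $B_3$ with $\limsup\|P_i\|(B_3)\le\|P\|(B_3)$. Lower semicontinuity gives the convergence of the measures.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:excess}]
We pass to subsequences freely. Adding boundaries to $T_i$ does not change the open sets in which it bounds.

\smallskip
\emph{Step 1: reduction to $\nu\le C\|T\|$.} Let $B_{2\rho}\subset U$ be a ball in which $T_i=\partial S_i$. By (C3), $T_i-T=R_i+\partial Q_i$, where $\M(R_i)\to0$ and $Q_i$ is supported within $o(1)$ of $M_i$. Thus $\partial(S_i-Q_i)=T+R_i$ in $B_{2\rho}$.

Apply Proposition~\ref{prop:proj} to $S_i-Q_i$, at scales that decrease slowly to zero. We get boundaries $T_i'$ in $M_i$ such that $T'_i\to T$ in $B_\rho$, and every limit of the measures $\|T_i'\|$ is at most $C\|T\|$ in $B_\rho$.

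Let $t<\rho$ satisfy $\nu(\partial B_t)=0$. Apply Lemma~\ref{lem:glue} to $T_i'-T_i$ with $\rho_2=t$, and let $\rho_1\uparrow t$ along a diagonal sequence. We obtain $W_i$ supported in $\overline B_t$, with $\M(W_i)\to0$, such that $T_i+\partial W_i\to T$ and
\[
\lim_{i\to\infty}\|T_i+\partial W_i\|\le C\|T\|\res B_t+\nu\res B_t^c.
\]

Choose finitely many balls $B_t$ of this kind whose union $U'$ satisfies $\nu(U\setminus U')<\eps$, and perform this operation in each of them in turn. Since $\|T\|\le\nu$, the successive limit measures do not charge their boundary spheres. So we may assume that $\|T_i\|\to\nu'$, where
\begin{equation}\label{eq:nu}
\nu'\le C\|T\|\res U'+\nu\res(U')^c.
\end{equation}

\smallskip
\emph{Step 2: blow-up.} Let $x\in U'$ be a point at which (C4) holds for $T$. We claim that for every sufficiently small $R$, and for all $i$ large depending on $R$, there is $W_i\in\I_{n-1}(M_i\cap B(x,R))$ with
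\begin{equation}\label{eq:claim}
\M(W_i)\le\eps\,\|T\|(\overline B(x,R)),\qquad
\|T_i+\partial W_i\|(\overline B(x,R))\le(1+\eps)\,\|T\|(\overline B(x,R)).
\end{equation}

Otherwise there are $R_j\to0$ such that, for each $j$, this fails for infinitely many $i$. Let $\Theta:=\lim_{R\to0}R^{2-n}\|T\|(B(x,R))$, and fix a small $\eta>0$. Choose a failing index $i_j$ so large that, after rescaling distances by $1/R_j$ around $x$, the following hold.
\begin{itemize}
\item The Hausdorff distance between $N_j:=R_j^{-1}M_{i_j}$ and $R_j^{-1}X$ is at most $1/j$, and so is the flat distance between $T_{i_j}$ and $T$.
\item The current $T_{i_j}$ bounds in $B_3$.
\item The measure $\|T_{i_j}\|$ exceeds the rescaling of $\nu'$ by at most $1/j$ on each of the sets $\overline B_3$ and $\overline B_1\setminus B_{1-\eta}$.
\end{itemize}

The spaces $R_j^{-1}(M_{i_j}\cup X)$, pointed at $x$, subconverge to a tangent cone $Y\in\mathcal L$. We realize this convergence in a proper subset of $\ell^\infty$, with a common base point. By (C4), the rescalings of $T$, and hence those of $T_{i_j}$, converge to $\theta\,\iota_\#\cur{\R^{n-2}}$.

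The image of $\iota$ is a union of lines through the base point. By (R2) it lies in the Euclidean factor of $Y$, so it is a linear subspace of dimension $n-2$. Thus $Y=\R^{n-2}\times C(\Sigma)$ for a circle $\Sigma$, possibly of length $2\pi$, and the limit current is $\theta P$. By lower semicontinuity, $|\theta|\,\omega_{n-2}\le\Theta$.

Take $P_j$ from Lemma~\ref{lem:flat}. Apply Lemma~\ref{lem:glue} to $\theta P_j-T_{i_j}$, with $\rho_1=1-\eta$, $\rho_2=1$ and $\rho=2$. In the rescaled metric we get $\M(W_j)\to0$ and, by \eqref{eq:nu},
\[
\limsup_{j\to\infty}\|T_{i_j}+\partial W_j\|(\overline B_1)\le|\theta|\,\omega_{n-2}+C\Theta\big(1-(1-\eta)^{n-2}\big)\le(1+C\eta)\,\Theta.
\]
If $C\eta<\eps$, then \eqref{eq:claim} holds for $R_j$ and $i_j$ when $j$ is large. This contradiction proves the claim.

\smallskip
\emph{Step 3: covering.} The measure $\|T\|$ has positive finite density almost everywhere, so the Vitali covering theorem applies to it. There are finitely many disjoint closed balls in $U'$ that satisfy the claim, have $\nu'$-null boundaries, and cover $U'$ up to $\|T\|$-measure $\eps$. Let $W_i$ be the sum of the corresponding currents. Then $\M(W_i)\le\eps\,\M(T)$, and by \eqref{eq:nu} and \eqref{eq:claim}
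\[
\limsup_{i\to\infty}\M(T_i+\partial W_i)\le(1+\eps)\|T\|(U)+C\eps+\nu(U^c)+\eps.
\]
Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Local minimizers (proof of Theorem~\ref{teo:local})}

The set $\mathcal E$ is closed in $U$ and contained in $X$. Let $x\in U\cap X$ be regular. By (R5), there is $\rho>0$ such that, for large $i$, the set $M_i\cap B(x,\rho)$ lies in a closed topological ball $K_i\subset M_i\cap U$. The current $T_i$ defines a class in $H_{n-2}(M_i,M_i\setminus K_i)\cong\check H^2(K_i)=0$. Hence it bounds in $B(x,\rho)$, and $x\notin\mathcal E$.

Pass to any subsequence along which $\|T_i\|\to\nu$, and let $S\in\I_{n-1}(X\cap U)$. Proposition~\ref{prop:proj} gives $S_i\in\I_{n-1}(M_i)$, supported within $o(1)$ of $\spt S$, such that $\partial S_i\to\partial S$ with bounded mass. By Proposition~\ref{prop:excess} and a diagonal argument, we can modify the $S_i$ inside $U$ so that $\|\partial S_i\|\to\|\partial S\|$.

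Then $T_i+\partial S_i\to T+\partial S$, and every limit of the mass measures is at most $\nu+\|\partial S\|$. Apply Proposition~\ref{prop:excess} to this sequence in the open set $U\setminus\mathcal E$. The resulting currents are competitors for $T_i$, so their mass is at least $\M(T_i)$. Letting $i\to\infty$ and then $\eps\to0$, we find
\begin{equation}\label{eq:final}
\nu(U\setminus\mathcal E)\le\|T+\partial S\|(U\setminus\mathcal E)+\|\partial S\|(\mathcal E).
\end{equation}
Since $\|T\|\le\nu$, the choice $S=0$ gives $\nu=\|T\|$ in $U\setminus\mathcal E$. This proves (i).

If $\|T\|(\mathcal E)=0$, then $\|\partial S\|(\mathcal E)=\|T+\partial S\|(\mathcal E)$, and \eqref{eq:final} becomes $\|T\|(U)\le\|T+\partial S\|(U)$. This proves (ii).

Finally, if the $T_i$ bound in $U$, then $\mathcal E$ is empty. If $|\Ric_{M_i}|\le n-1$, then the singular set of $X$ has Hausdorff dimension at most $n-4$ by \cite{CN}. Since $\|T\|$ vanishes on $\mathcal H^{n-2}$-null sets, $\|T\|(\mathcal E)=0$.\qed

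\section{Possible generalizations}\label{sec:gen}

We indicate where our assumptions were used. No result is claimed in this section.

\subsection{Synthetic curvature bounds}

Apart from the facts (R1)--(R6), the proof of Theorem~\ref{teo:main} uses the smoothness of the $M_i$ mainly through Poincar\'e duality: in Lemma~\ref{lem:weil}, and to show that cycles dual to $c_i$ bound locally. We expect an analogous statement for sequences of oriented noncollapsed RCD spaces without boundary, whose fundamental currents are studied in \cite{BBP,MoP}.

\subsection{Higher codimension}

In codimension $m$ our construction would need dual systems of depth $m$, and hence the vanishing of $H_c^{n-j}(Y)$ for $0<j<m$. This fails already for $j=2$, as the Eguchi--Hanson space shows. So the method stops at codimension two, and question \textit{(Q2)} requires a different argument.

\appendix

\section{Appendix: partitions adapted to a current}

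\begin{proof}[Proof of Lemma~\ref{lem:part}]
We choose the radii one at a time. For each $S\in\mathcal F$ we keep a list of currents, which initially consists of $S$ and $\partial S$. At step $a$ we set $E_a:=B(x_a,t_a)$ and replace each member $G$ with
\[
G\res E_a,\qquad G\res E_a^c,\qquad\slice_{x_a,t_a}G,
\]
discarding the zero currents. Members of dimension zero are not sliced. A member is thus described by its initial current and by a word that records the operation applied at each step.

The first and the third operation confine the support to $\overline B(x_a,3h)$. So for a member that meets a given ball of radius $10h$, the second operation was applied at all steps outside a fixed set of at most $C$ indices. In particular, at most $C$ members meet such a ball.

At step $a$, only the members that meet $\overline B(x_a,3h)$ can change. By (C2) and Chebyshev's inequality, we can choose $t_a\in(2h,3h)$ so that, for each of them, the slice is integral, is concentrated on the same atom of the algebra generated by the previous balls as $G$, and satisfies
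\[
\M(\slice_{x_a,t_a}G)\le Ch^{-1}\|G\|(B(x_a,3h)).
\]
At the end, each member is concentrated on a single cell. By induction on the number of slices, a member of dimension $\dim S-k$ that meets $\overline V_0$ has mass bounded by the right-hand side of \eqref{eq:pieces}.

The identities
\[
\partial(G\res E)=(\partial G)\res E+\slice G,\quad
\partial(G\res E^c)=(\partial G)\res E^c-\slice G,\quad
\partial\slice G=-\slice\partial G
\]
show that the boundary of a member is a signed sum of distinct members. Their descriptions differ from the original one by an additional slice, or by the replacement of $S$ with $\partial S$. Since the balls cover $M^h$, each final member is confined to one of them, and so are the members in its boundary. Hence there are at most $C$ of these.

Restriction to a cell either keeps a final member or annihilates it. It follows that each piece $S_{V_0\dots V_k}$ is a signed sum of at most $C$ members, all supported in $V_0^{Ch}$. This proves \eqref{eq:pieces}.

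For the last assertion, run the procedure also on the final lists of the $2h$-partition. These contain at most $C$ members near each point, so each radius is subject to at most $C$ further conditions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weil}]
Regard $p$ as a map $M\to M$ that is constant on cells. By \eqref{eq:prism}, the cocycle $p^*\gamma$ is cohomologous to $\gamma$. The current $\cur M\frown\gamma$ does not change if we replace $\gamma$ with $p^*\gamma$, refine the partition, and label each new cell of $M$ with one of its own points. Continuing the procedure above with very small balls, we may therefore assume that the cells are much smaller than the convexity radius of $M$.

Let $[V_0\dots V_j]$ be the geodesic simplex with vertices $pV_0,\dots,pV_j$, defined by iterated coning. For a $k$-cycle $T$ in $M$ with integral pieces, set
\[
\Pi T:=\sum T_{V_0\dots V_k}(1)\,[V_0\dots V_k],\qquad
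\Gamma:=\sum_{j=0}^k\ \sum_{V_0,\dots,V_j}[V_0\dots V_j]\times T_{V_0\dots V_j}.
\]
By \eqref{eq:leibniz}, $\Pi T$ is a singular cycle.

Let $\Delta_j:=\sum[V_0\dots V_j]\times\partial T_{V_0\dots V_j}$ for $0\le j<k$, and $\Delta_{-1}=\Delta_k:=0$. Again by \eqref{eq:leibniz}, the $j$-th term of $\Gamma$ has boundary $(-1)^j(\Delta_{j-1}+\Delta_j)$. So $\Gamma$ is an integral cycle in $M\times M$, supported near the diagonal. Its two projections are $\Pi T$ and $T$, and the two projection maps are homotopic near the diagonal. Hence $\Pi T$ represents the homology class of $T$.

In particular $\Pi\cur M$ represents the fundamental class. Since $\langle\cur M,e\rangle$ is the value of $e$ on $\Pi\cur M$, the second assertion follows. By the definition of the pieces, $\Pi(\cur M\frown\gamma)$ is the Alexander--Whitney cap product of $\Pi\cur M$ with $\gamma$. This gives the first assertion.
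\end{proof}

\end{document}
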